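\documentclass[12pt, reqno]{amsart}

\usepackage[colorlinks=true, citecolor=red]{hyperref}
\usepackage{fullpage}
\usepackage{amssymb}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cond}{\mathfrak{c}}
\newcommand{\tor}{\mathsf{t}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}^{\times}}
\newcommand{\nm}[1]{|#1|_F}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\title{Subconvexity for $\GL_3$ L-functions twisted by characters of composite modulus}
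\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound $\GL_3$ $L$-functions twisted by a character of arbitrary modulus $q$, jointly in the $q$ and $t$-aspects and without assuming self-duality. The exponent is $3/5$ when $q$ has only small prime factors, and also for every $q\leq (1+|t|)^{3/2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of Results}

Fix a Hecke-Maass cusp form $\pi$ for $\SL_3(\Z)$, with Hecke eigenvalues $\lambda(n)=\lambda(1,n)$. Given a primitive character $\chi$ to any modulus $q\geq 1$, we study the entire function
\begin{equation}
L(s,\pi\times\chi)=\sum_{n=1}^\infty \frac{\lambda(n)\chi(n)}{n^s}\qquad (\operatorname{Re}(s)>1)
\end{equation}
at $s=\frac12+it$. Write $T=1+|t|$. The problem is to find a small exponent $\theta$ such that
\begin{equation}
L(\tfrac12+it,\pi\times\chi)\ll_{\pi,\varepsilon}(qT)^{\theta+\varepsilon}.
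\end{equation}
Convexity gives $\theta=\frac34$, and the Lindel\"of hypothesis predicts $\theta=0$. K\i ral, Kuan and Lesesvre \cite{KKL} obtained $\theta=\frac34-\frac3{40}$ when $q$ is a prime smaller than $t^{8/7}$. Our main result makes no assumption on the modulus.

\begin{theorem}\label{theorem}
Let $\pi$ be a Hecke-Maass cusp form for $\SL_3(\Z)$, let $\chi$ be a primitive character modulo $q\geq1$, and let $t\in\R$. Let $Y=rR$, where $r$ is any divisor of $q$ and $1\leq R\leq T$. Then
\begin{equation}
L(\tfrac12+it,\pi\times\chi)\ll_{\pi,\varepsilon}(qT)^{\varepsilon}\Big(Y^{3/2}+\frac{qT}{Y}\Big).
\end{equation}
\end{theorem}

The divisor $r$ need not be squarefree, nor coprime to $q/r$. The two terms balance at $Y=(qT)^{2/5}$.

\begin{corollary}\label{corollary}
If $q$ has a divisor between $(qT)^{2/5}/T$ and $(qT)^{2/5}$, and in particular if $q\leq T^{3/2}$, then
\begin{equation}\label{eq:cor1}
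L(\tfrac12+it,\pi\times\chi)\ll_{\pi,\varepsilon}(qT)^{\frac34-\frac3{20}+\varepsilon}.
\end{equation}
For all $q$ and $t$, with $P$ the largest prime factor of $q$ (and $P=1$ if $q=1$), we have
\begin{equation}\label{eq:cor2}
L(\tfrac12+it,\pi\times\chi)\ll_{\pi,\varepsilon}\big(q(T+P)\big)^{\frac35+\varepsilon}.
\end{equation}
\end{corollary}

The bound \eqref{eq:cor1} doubles the saving of \cite{KKL}, widens its range and removes the primality of $q$. The bound \eqref{eq:cor2} needs no help from $t$. At the central point it gives the exponent $\frac35(1+\delta)$ for every modulus whose prime factors are at most $q^{\delta}$, whether it is squarefree, a prime power or a mixture of the two.

\subsection{Previous Results}

For general $\pi$, the first subconvex bound in the $t$-aspect is due to Munshi \cite{Mun3}, with $\theta=\frac{11}{16}$. Aggarwal \cite{Agg} lowered this to $\frac{27}{40}$, and Aggarwal, Leung and Munshi \cite{ALM} to $\frac58$. For prime $q$, subconvexity was also first proved by Munshi \cite{Mun4}. Holowinsky and Nelson \cite{HN} reached $\frac34-\frac1{36}$, and Lin \cite{Lin} made this exponent hybrid. Huang and Xu \cite{HX} then proved the bound $q^{23/32+\varepsilon}T^{27/40+\varepsilon}$. Berta \cite{Ber} treats prime conductors over number fields.

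Composite moduli have been approached according to their shape. Munshi \cite{Mun2} and Sun \cite{Sun} considered products of two primes of suitable sizes. For $q=p^k$, Sun and Zhao \cite{SZ} obtained $p^{3/4}q^{27/40+\varepsilon}$ at the central point, and Wang and Zhu \cite{WZ} extended this to $p^{3/4}(qT)^{27/40+\varepsilon}$. In that case \eqref{eq:cor2} gives $p^{3/5}(qT)^{3/5+\varepsilon}$.

More is known for self-dual $\pi$, through the positivity method of Li \cite{Li} and Blomer \cite{Blo12}. In the $t$-aspect, Lin, Nunes and Qi \cite{LNQ} reached $\frac35$, and Dasgupta, Leung and Young \cite{DLY} reached $\frac47$. The statement closest to ours is that of Ganguly, Humphries, Lin and Nunes \cite{GHLN}. They prove \eqref{eq:cor1} for self-dual $\pi$ when $q$ has a coprime factorization of suitable shape. The use of a divisor of $q$ alongside $t$ goes back to Heath-Brown \cite{HB}.

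We do not use the delta method. Instead we apply the Cauchy-Schwarz inequality to $\pi$ and a sum of Poincar\'e series, which amounts to placing $\pi$ in a family of size $Y^3$. This follows the use of the $\GL_3$ Kuznetsov formula by Blomer and Buttcane \cite{Blo13,BB}, and of short families by Nelson \cite{Nel}. The Kloosterman sums are opened with a formula of K\i ral and Nakasuji \cite{KN}. The subsequent use of reciprocity, multiplicative characters and the large sieve is borrowed from \cite{ALM,DLY}.

To treat all moduli at once, we never evaluate the local integrals and only bound their $L^2$-norms. This suffices because the second moments of Dirichlet $L$-functions which appear on the dual side have small variance (Lemma \ref{lem:variance}).

\smallskip

\noindent\textit{Remark.} One would like \eqref{eq:cor1} for all $q$ and $t$, and we do not prove this. For prime $q$ and bounded $t$, Theorem \ref{theorem} is weaker than convexity. The Weyl exponent $\frac12$ would require further cancellation in the dual sum.

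\subsection*{Structure of the paper}

Section \ref{sec:setting} reduces the theorem to the norm of a sum of Poincar\'e series. Section \ref{sec:summation} expresses this norm by Kloosterman sums and applies Poisson summation. The resulting integrals, character sums and $L$-functions are bounded in Sections \ref{sec:integrals}, \ref{sec:arithmetic} and \ref{sec:variance}. These estimates are assembled in Section \ref{sec:assembly}, and the proof ends in Section \ref{sec:end}.

\subsection*{Notations}

Put $C=qT$, $e(x)=e^{2\pi ix}$, $x^+=\max(1,x)$ and $x^-=\min(1,x)$. We write $A\lesssim B$ for $A\ll_{\pi,\varepsilon}C^\varepsilon B$, and $n\sim N$ for $N<n\leq 2N$. A quantity is negligible if it is $O_A(C^{-A})$ for all $A$.

Let $\Sigma$ consist of $\infty$ and the primes dividing $q$. Given positive numbers $X_v$ for $v\in\Sigma$, we write $X=\prod_vX_v$. Our local statements treat all places together, with two conventions.
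\begin{itemize}
\item At $v=\infty$, relations between sizes and conductors hold up to factors $C^{\varepsilon}$, and ``vanishes'' means ``is negligible'', with rapid decay in any unbounded parameter. At a prime these relations are exact.
\item At a prime $p$, the symbol $\lesssim$ hides a factor $O_\varepsilon(\Delta_p^\varepsilon)$, where $\Delta_p$ bounds the local parameters and their inverses. We always have $\prod_p\Delta_p\ll C^{O(1)}$ and $O(1)^{\#\Sigma}\lesssim1$, so local estimates may be multiplied.
\end{itemize}

\section{Setting}\label{sec:setting}

\subsection{Approximate functional equation}

By convexity we may assume that $C$ is large and $C^{1/4}\leq Y\leq C^{1/2}$. From \cite[Theorem 5.3]{IK} and a dyadic partition,
\begin{equation}\label{eq:afe}
L(\tfrac12+it,\pi\times\chi)\lesssim 1+\sup_{N\lesssim C^{3/2}}\frac{|S(N)|}{N^{1/2}},\qquad S(N)=\sum_{n}\lambda(n)\chi(n)n^{-it}V\Big(\frac nN\Big).
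\end{equation}
The supremum is also over smooth functions $V$ supported in $[1,2]$ with $V^{(j)}\ll_j1$.

\subsection{Local harmonic analysis}

Let $F=\prod_{v\in\Sigma}\Q_v$, $\nm{x}=\prod_v|x|_v$ and $\oo=\Z[1/q]$. With $\{\cdot\}_p$ the $p$-adic fractional part, put
\[
\psi(x)=e\Big(x_\infty-\sum_{p\mid q}\{x_p\}_p\Big).
\]
Then $\oo$ is a lattice of covolume one in $F$, self-dual with respect to $\psi$. For nonzero $c\in\oo$, the number $\nm c$ is the positive integer prime to $q$ which generates $c\oo$. We call $c/\nm c\in\oo^\times$ the unit part of $c$.

Let $\G=\prod_v\G_v=\R_{>0}\times\prod_{p\mid q}\Z_p^\times$, so that $F^\times=\G\times\oo^\times$. We give $\Z_p^\times$ volume one and use the dual measure on characters. The conductor of a character $\xi$ of $\G_v$ is denoted by $\cond(\xi)$, with $\cond(x^{i\tau})=1+|\tau|$. For $f$ supported on a coset of $\G_v$, put $\widehat f(\xi)=\int f\xi\dx x$. Here $\xi$ is extended unitarily to $\Q_v^\times$, and the choice of extension does not affect $|\widehat f|$.

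Let $\omega$ be the character of $F^\times/\oo^\times$ with $\omega(n)=\chi(n)n^{-it}$ for positive integers $n$ prime to $q$. Its local conductors are $C_\infty=T$ and the $p$-parts $C_p$ of $q$. Likewise let $Y_\infty=R$ and let $Y_p$ be the $p$-part of $r$. Thus
\begin{equation}
1\leq Y_v\leq C_v\qquad(v\in\Sigma).
\end{equation}

A \emph{bump at scale $a$} on $\Q_p^\times$ is the indicator function of $|x|_p=a$. On $\R^\times$ it is a smooth function $\beta$, supported on $x\asymp a$ or on $-x\asymp a$, with $x^j\beta^{(j)}(x)\lesssim1$ for each $j$.

\begin{lemma}\label{lem:gauss}
If $\beta$ is a bump at scale $a$ on $\Q_v^\times$, then
\[
\int\beta(x)\xi(x)\psi_v(\pm x)\dx x\lesssim (a^+)^{-1/2}.
\]
The integral vanishes unless $\cond(\xi)=a^+$, or else $v=p$, $a=p$ and $\cond(\xi)=1$.
\end{lemma}

\begin{proof}
At a prime this is the evaluation of Gauss sums. At infinity it follows from integration by parts and the second derivative test.
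\end{proof}

Write $\xi\leq Z$ if $\cond(\xi_v)\leq Z_v$ at every place under consideration. The hybrid large sieve \cite[Theorem 2]{Gal}, in dual form, states that
\begin{equation}\label{eq:sieve}
\sum_{\substack{s\leq M\\ (s,q)=1}}\Big|\int_{\xi\leq Z}b(\xi)\xi(s)\dd\xi\Big|^2\ll(M+Z)\int|b(\xi)|^2\dd\xi .
\end{equation}

\subsection{Poincar\'e series}

Let $G=\PGL_3(F)$ and $\Gamma=\SL_3(\oo)\subset G$. Let $U$ be the upper unipotent group, with the character $\psi(u)=\psi(u_{12}+u_{23})$. Put
\[
\tor(y)=\begin{pmatrix}y_1y_2&&\\&y_1&\\&&1\end{pmatrix},\qquad \mathsf a(n)=\begin{pmatrix}n&&\\&1&\\&&1\end{pmatrix},\qquad \bar u(x)=\begin{pmatrix}1&&\\x_1&1&\\x_3&x_2&1\end{pmatrix}.
\]
On the open set of elements $u\,\tor(y)\bar u(x)$ we use the Haar measure $\nm{y_1y_2}^{-2}\dd u\dx y\dd x$. The covolume of $\Gamma$ is then $\lesssim1$.

Lift $\pi$ to a function $\phi$ on $\Gamma\backslash G$ which is spherical at every place. For positive integers $n$ prime to $q$,
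\begin{equation}\label{eq:fourier}
\int_{U(\oo)\backslash U(F)}\phi(ug)\overline{\psi(nu_{12}+u_{23})}\dd u=\frac{\lambda(n)}{n}\mathcal W(\mathsf a(n)g).
\end{equation}
Here $\mathcal W=\prod_v\mathcal W_v$ is the spherical Whittaker function, with $\mathcal W_p(1)=1$.

Define $H(u\,\tor(y)\bar u(x))=\psi(u)h(y)\nu(x)$, and $H=0$ elsewhere. The functions $h$ and $\nu$ are products of the following nonnegative functions of mass one.
\begin{itemize}
\item At a prime, $h_p$ is the indicator function of $(\Z_p^\times)^2$, and $\nu_p$ is $Y_p^4$ times that of the subgroup $|x_1|_p,|x_2|_p\leq Y_p^{-1}$, $|x_3|_p\leq Y_p^{-2}$.
\item At infinity, $h_\infty$ is smooth and supported near a point $y\in\R_{>0}^2$ with $\mathcal W_\infty(\tor(y))\neq0$. We take $\nu_\infty(x)=R^4\nu_0(Rx_1,Rx_2,R^2x_3)$, with $\nu_0$ smooth and supported near $0$. Both $h_\infty$ and $\nu_0$ depend only on $\pi$.
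\end{itemize}
The Poincar\'e series
\[
\mathcal P_n(g)=\frac1n\sum_{\gamma\in U(\oo)\backslash\Gamma}H(\mathsf a(n)\gamma g)
\]
are locally finite sums, with compact support in $\Gamma\backslash G$.

\begin{lemma}\label{lem:cauchy}
If the supports of $h_\infty$ and $\nu_0$ are small enough, then
\[
|S(N)|^2\lesssim\frac1Y\Big\|\sum_{(n,q)=1}\overline{\omega(n)V(n/N)}\,\mathcal P_n\Big\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathsf z(\zeta)=I+\zeta E_{13}$. Let $\phi'(g)$ be the mean of $\phi(g\mathsf z(\zeta))$ over $\zeta\in[0,R]\times\prod_pY_p^{-1}\Z_p$. Unfolding and \eqref{eq:fourier} give $\langle\phi',\mathcal P_n\rangle=\kappa\lambda(n)$, where $\kappa$ is the mean over $\zeta$ of
\[
\iint\mathcal W\big(\tor(y)\,\mathsf z(-\zeta)\bar u(x)\mathsf z(\zeta)\big)h(y)\nu(x)\nm{y_1y_2}^{-2}\dx y\dd x .
\]
We could insert $\mathsf z(-\zeta)$ because $\psi$ is trivial on the center of $U$. Now
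\[
\mathsf z(-\zeta)\bar u(x)\mathsf z(\zeta)=\begin{pmatrix}1-\zeta x_3&-\zeta x_2&-\zeta^2x_3\\x_1&1&\zeta x_1\\x_3&x_2&1+\zeta x_3\end{pmatrix}.
\]
This matrix lies in $\SL_3(\Z_p)$ for $p\mid q$, and is as close to the identity as we wish at infinity. Hence $|\kappa|\gg1$.

By \cite[Theorem 1.1]{Oh}, a spherical matrix coefficient of a unitary representation of $\SL_3(\Q_v)$ without invariant vectors is bounded at $\operatorname{diag}(\zeta,1,\zeta^{-1})$ by the Harish-Chandra function of $\SL_2(\Q_v)$ at $\operatorname{diag}(\zeta,\zeta^{-1})$. The matrix coefficient of $\phi$ at $\mathsf z(\zeta)$ is therefore $\lesssim\prod_v(|\zeta|_v^+)^{-1}$ in our range. Averaging gives $\|\phi'\|_2^2\lesssim1/Y$, and the lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{Summation formulas}\label{sec:summation}

\subsection{The Kloosterman term}

Let $w_0$ be the antidiagonal matrix with entries $1,-1,1$. For nonzero $D_1,D_2\in\oo$, define
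\[
\Kl(n_1,n_2;D_1,D_2)=\sum\psi(n_2u_{12}+u_{23})\psi(n_1u'_{12}+u'_{23}).
\]
The sum is over the elements $u\,w_0\operatorname{diag}(D_1,D_2/D_1,1/D_2)\,u'$ of $U(\oo)\backslash\Gamma/U(\oo)$.

\begin{lemma}\label{lem:kuznetsov}
For positive integers $n_1,n_2\asymp N$ prime to $q$,
\[
Y^{-4}\langle\mathcal P_{n_2},\mathcal P_{n_1}\rangle=O(\delta_{n_1=n_2})+\sum_{D_1,D_2}\frac{\Kl(n_1,n_2;D_1,D_2)}{\nm{D_1D_2}}\,\Phi\Big(\frac{n_1D_2}{D_1^2},\frac{n_2D_1}{D_2^2}\Big).
\]
Here $\Phi=\prod_v\Phi_v$ and, with $u_4=u_1u_2-u_3$,
\begin{equation}\label{eq:Phi}
\Phi_v(y)=\int_{\Q_v^3}\overline{\psi_v}\Big(u_1+u_2+\frac{y_1u_2}{u_3}+\frac{y_2u_1}{u_4}\Big)\Omega_v\Big(\frac{y_1u_4}{u_3^2},\frac{y_2u_3}{u_4^2};\frac{u_2}{u_4},\frac{u_1}{u_3},\frac1{u_3}\Big)\frac{\dd u}{|y_1y_2|_v}.
\end{equation}
The weight $\Omega_p(y;x)$ is the indicator function of the support of $h_p(y)\nu_p(x)$. The weight $\Omega_\infty(y;x)$ is a fixed smooth function of $(y,Rx_1,Rx_2,R^2x_3)$ with compact support in $\R_{>0}^2\times\R^3$.
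\end{lemma}

\begin{proof}
Unfold $\mathcal P_{n_1}$ and sort the terms of $\mathcal P_{n_2}$ by Bruhat cells, as in \cite{BFG}. A double coset contributes only if the two characters of $U$ agree on its stabilizer. This excludes the simple reflections. For the identity it forces $n_1=n_2$, and the contribution is $\int_{U\backslash G}|H|^2\asymp Y^4$.

Put $D_1=\gamma_{31}$ and $D_2=\gamma_{21}\gamma_{32}-\gamma_{22}\gamma_{31}$. In the cell $D_1\neq0=D_2$, the vectors $(\gamma_{21},\gamma_{22})$ and $(\gamma_{31},\gamma_{32})$ are multiples of one primitive vector. Its first entry is, up to a unit, $D'=\gamma_{23}\gamma_{31}-\gamma_{21}\gamma_{33}$. Thus $D'\mid D_1$. The characters agree only if $D'^2=n_2D_1$, which then implies $n_2\mid D_1$. For $g=\mathsf a(n_2)\gamma\mathsf a(n_1)^{-1}$ we get $\nm{g_{31}^3/\det g}\gg1$, whereas the support of $H$ requires this to be $O(Y^{-6})$. So this cell does not contribute. Replacing $\gamma$ by $\gamma^{-1}$ disposes of the cell $D_1=0\neq D_2$.

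For the long element, let $y$ be the argument of $\Phi$ in the statement. The moduli $D_1,D_2$ contribute
\[
\frac{\Kl(n_1,n_2;D_1,D_2)}{n_1n_2}\int_{U\backslash G}\int_UH(\tor(y)w_0ug)\overline{\psi(u)H(g)}\dd u\dd g .
\]
If $u$ has entries $u_{12}=u_1$, $u_{23}=u_2$, $u_{13}=u_3$, then
\[
w_0u=\begin{pmatrix}1&-u_1/u_4&1/u_3\\&1&-u_2/u_3\\&&1\end{pmatrix}\begin{pmatrix}1/u_4&&\\&u_4/u_3&\\&&u_3\end{pmatrix}\bar u\Big(\frac{u_2}{u_4},\frac{u_1}{u_3},\frac1{u_3}\Big).
\]
Since $\nm{y_1y_2}=n_1n_2/\nm{D_1D_2}$, we obtain \eqref{eq:Phi} with
\[
\Omega(y;x)=Y^{-4}\int H(\tor(y)\bar u(x)g)\overline{H(g)}\dd g,
\]
where $g$ runs over the elements $\tor(y')\bar u(x')$. This function has the stated shape.
\end{proof}

K\i ral and Nakasuji \cite[(1.2), (1.3)]{KN} proved that
\begin{equation}\label{eq:KN}
\Kl(n_1,n_2;D_1,D_2)=\sum_{\substack{fc_1=D_1\\ fc_2=D_2}}f\sideset{}{^*}\sum_{\substack{j\bmod f\\ f\mid c_2+c_1j}}S\Big(n_1,\frac{c_2+c_1j}{f};c_1\Big)S\Big(n_2,\frac{c_1+c_2\bar j}{f};c_2\Big).
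\end{equation}
In our setting $f$ is a positive integer prime to $q$, and $S(m,n;c)=\sum_{b\in(\oo/c)^\times}\psi((mb+n\bar b)/c)$. Their formula is stated over $\Z$, for arbitrary characters of $U$. Multiplying by a diagonal matrix of units reduces \eqref{eq:KN} to that statement, with positive moduli prime to $q$.

\subsection{Poisson summation}

Extend $V(n/N)$ to $F$ by requiring $|n|_p=1$ for $p\mid q$. We insert \eqref{eq:KN} and apply Poisson summation over $n_1,n_2\in\oo$. Lemmas \ref{lem:cauchy} and \ref{lem:kuznetsov} give
\begin{equation}\label{eq:E}
\frac{|S(N)|^2}{N}\lesssim Y^3(1+|\E|),\qquad \E=\frac1N\sum_{f,c_1,c_2}\frac1{f\nm{c_1c_2}}\sum_{\substack{m_1,m_2\in\oo\\ (m_i,c_i)=1}}\mathcal C\,\mathcal I .
\end{equation}
With $\overline{m_i}$ the inverse of $m_i$ modulo $c_i$, the arithmetic and analytic parts are
\begin{align}
\mathcal C&=\sideset{}{^*}\sum_{\substack{j\bmod f\\ f\mid c_2+c_1j}}\psi\Big(\frac{(c_2+c_1j)\overline{m_1}}{fc_1}+\frac{(c_1+c_2\bar j)\overline{m_2}}{fc_2}\Big),\\
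\mathcal I&=\iint_{F^2}\omega\Big(\frac{n_1}{n_2}\Big)V\Big(\frac{n_1}N\Big)\overline{V\Big(\frac{n_2}N\Big)}\Phi(y_1,y_2)\psi(\alpha_1+\alpha_2)\dd n_1\dd n_2,
\end{align}
where $y_1=n_1c_2/(fc_1^2)$, $y_2=n_2c_1/(fc_2^2)$ and $\alpha_i=n_im_i/c_i$.

At each place, partition each of $y_1,y_2,\alpha_1,\alpha_2$ into bumps, omitting $\alpha_i$ when $m_i=0$. We call a choice of these bumps a \emph{box}, and write its scales as
\[
|y_1|_v\asymp d_{1,v}^2/d_{2,v},\qquad |y_2|_v\asymp d_{2,v}^2/d_{1,v},\qquad |\alpha_i|_v\asymp a_{i,v}.
\]
Let $\Phi_v^\square$ be the product of $\Phi_v$ with the bumps in $y_1,y_2$. A box determines the unit parts of $c_i$ and $m_i$, and forces
\begin{equation}\label{eq:sizes}
f\nm{c_i}\asymp N/d_i,\qquad f\nm{m_i}\asymp a_i/d_i .
\end{equation}

Suppose now that $m_1m_2\neq0$. Put
\[
w_1=\frac{y_1}{\alpha_1}=\frac{c_2}{fc_1m_1},\qquad w_2=\frac{y_2}{\alpha_2}=\frac{c_1}{fc_2m_2},\qquad s=f^2\nm{m_1m_2},\qquad M_v=\frac{a_{1,v}a_{2,v}}{d_{1,v}d_{2,v}},
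\]
so that $s\asymp M$. Insert redundant smooth cutoffs for $f\nm{c_i}$, change variables from $n_i$ to $\alpha_i$, and remove $V$ by Mellin inversion. The contribution of the box becomes a superposition, of total mass $\lesssim1$, of sums
\begin{equation}\label{eq:Ebox}
\E_\square=\frac1{M^{1/2}}\sum_{f,m_1,m_2}\epsilon(f,m_1,m_2)\sum_{\substack{c_1,c_2\\(c_i,m_i)=1}}\frac{\omega(c_1/c_2)\beta(f\nm{c_1})\beta(f\nm{c_2})}{\nm{c_1c_2}^{1/2}}\,\mathcal C\,\K(w_1,w_2).
\end{equation}
Here $|\epsilon|\leq1$, each $\beta$ denotes some bump at the scale of its argument, and $\K=\prod_v\K_v$ with
\begin{equation}\label{eq:K}
\K_v(w)=(a_{1,v}a_{2,v})^{1/2}\iint\omega_v\Big(\frac{\alpha_1}{\alpha_2}\Big)\beta(\alpha_1)\beta(\alpha_2)\Phi^\square_v(\alpha_1w_1,\alpha_2w_2)\psi_v(\alpha_1+\alpha_2)\dx\alpha .
\end{equation}

\section{Final bounds}

\subsection{Bounds on the integrals}\label{sec:integrals}

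In this subsection we fix a place $v$. We omit it from the notation, except in $C_v$ and $Y_v$. Put
\[
b_i=\frac{d_i}{\min(d_1,d_2)^{1/2}},\qquad\text{so that}\qquad d_i=b_i\min(b_1,b_2).
\]

\begin{lemma}\label{lem:Phi}
The function $\Phi^\square$ is zero unless $b_1,b_2\geq Y_v$. Its Mellin transform $\widehat{\Phi^\square}(\xi_1,\xi_2)$ has the following properties, which also hold with the indices exchanged.
\begin{enumerate}
\item[(a)] It vanishes unless $\cond(\xi_1)\leq b_1$.
\item[(b)] If $b_1>\max(b_2,C_v)$, it vanishes unless $\cond(\xi_1)=b_1$.
\item[(c)] For every $\xi_1$,
\[
\int|\widehat{\Phi^\square}(\xi_1,\xi_2)|^2\dd\xi_2\lesssim\frac1{d_1\max(d_1,d_2)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the support of the integrand in \eqref{eq:Phi} we have $|u_3|\asymp d_1$ and $|u_4|\asymp d_2$. The last three arguments of $\Omega$ satisfy $x_3=1/u_3$ and $x_1x_2-x_3=1/u_4$. Hence $d_1,d_2\geq Y_v^2$, which is the first claim.

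Substitute
\[
u_3=zu_1u_2,\qquad u_4=(1-z)u_1u_2,\qquad y_1=zu_1u_1',\qquad y_2=(1-z)u_2u_2'.
\]
The phase becomes $u_1+u_1'+u_2+u_2'$. The arguments of $\Omega$ become monomials in the six quantities $u_1,u_1',u_2,u_2',z,1-z$. Partition each of them into bumps, and at infinity separate them by Mellin inversion. Since $|u_3u_4|\asymp|y_1y_2|$, each piece of $\widehat{\Phi^\square}$ is a superposition, of mass $\lesssim1$, of products
\begin{equation}\label{eq:pieces}
g_1(\xi_1)g_1'(\xi_1)g_2(\xi_2)g_2'(\xi_2)\int\beta(z)\beta(1-z)\xi_1(z)\xi_2(1-z)\frac{\dd z}{|z(1-z)|}.
\end{equation}
Here $g_i$ and $g_i'$ are integrals as in Lemma \ref{lem:gauss}, at the scales of $u_i$ and $u_i'$.

We have $|z|/|1-z|\asymp d_1/d_2$, so $|z|\gg d_1/\max(d_1,d_2)$ and $|u_1u_1'|=|y_1/z|\ll b_1^2$. One of $|u_1|,|u_1'|$ is thus at most $b_1$, and Lemma \ref{lem:gauss} gives (a). If $b_1>b_2$, then $|z|\asymp1$ and one of $|u_1|,|u_1'|$ is at least $b_1$. This gives (b), the exceptional case of Lemma \ref{lem:gauss} being excluded by $b_1>C_p\geq p$.

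By Lemma \ref{lem:gauss}, the first four factors of \eqref{eq:pieces} have a product of squared modulus
\[
\lesssim|u_1u_1'u_2u_2'|^{-1}\asymp\frac{|z(1-z)|}{d_1d_2}.
\]
By Plancherel, the squared $L^2$-norm in $\xi_2$ of the last factor is $\lesssim\min(|z|,|1-z|)/(|z|^2|1-z|)$. The product of these two bounds is the right side of (c).

Finally we sum the pieces. Since $|u_i|\ll d_i$ and $|zu_1u_2|\asymp d_1$, there are logarithmically many for each scale of $z$. When $|z|>d_1d_2$ we bound the first four factors trivially. The norm of the piece is then $\lesssim|z|^{-1}$, and these norms sum to an admissible amount.
\end{proof}

Put $Q_i=\max(C_v,b_i)$ and $\rho_i=Q_i/a_i$. Generically $\rho_i=1$, and a larger value reflects a drop of conductor. Let $\N=\iint|\K|^2\dx w$.

\begin{lemma}\label{lem:K}
Order the indices so that $b_1\geq b_2$. Unless $\K$ vanishes, the following statements hold.
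\begin{enumerate}
\item[(a)] We have $\rho_i\geq1$, with equality if $b_i<C_v$. Also $\rho_1=1$ if $b_1>\max(b_2,C_v)$.
\item[(b)] In the variable $\xi_i$, the transform $\widehat\K$ is supported on a translate of the set of characters of conductor at most $\min(b_i,a_i^+)$. It also vanishes unless $\cond(\xi_i)\leq b_i$.
\item[(c)] We have $\displaystyle\N\lesssim\frac1{b_1b_2^2}\min\Big(\frac{a_2^-}{\rho_1},\frac{a_1^-}{\rho_2}\Big)$.
\item[(d)] On the support of $\K$, we have $|w_1|\asymp b_1^2/a_1\leq b_1\rho_1$ and $|w_2|\asymp b_2^3/(b_1a_2)\leq b_2\rho_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:K}, $\widehat\K$ is the product of $(a_1a_2)^{1/2}\widehat{\Phi^\square}$ with two integrals as in Lemma \ref{lem:gauss}. They are at the scales $a_1,a_2$, with the characters $\omega\bar\xi_1$ and $\bar\omega\bar\xi_2$. Parts (a) and (b) thus follow from Lemma \ref{lem:Phi}(a),(b). We also get $|\widehat\K|^2\lesssim a_1^-a_2^-|\widehat{\Phi^\square}|^2$.

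For (c), fix $\xi_i$ and integrate over the other character using Lemma \ref{lem:Phi}(c). This gives $a_1^-a_2^-/(b_ib_1b_2^2)$. The character $\xi_i$ ranges over a set of measure $\lesssim\min(b_i,a_i^+)$, and $a_i^-\min(b_i,a_i^+)=b_i/\rho_i$ by (a). Part (d) restates $w_i=y_i/\alpha_i$.
\end{proof}

Together with \eqref{eq:sizes}, these lemmas confine all the scales of a contributing box to a range $C^{O(1)}$. There are $\lesssim1$ integers of that size composed of primes dividing $q$. Hence only $\lesssim1$ boxes contribute.

\subsection{Bound on the character sums}\label{sec:arithmetic}

Fix $f$ and nonzero $m_1,m_2$, and put
\[
s'=f\operatorname{lcm}(\nm{m_1},\nm{m_2}),\qquad\text{so that}\qquad s^{1/2}\leq s'\leq s.
\]
Write $c_i=g_ic_i'$, where $c_i'$ is a positive integer prime to $qs$ and $g_i$ involves only primes dividing $qs$. In a given box there are $\lesssim1$ choices of $g_1,g_2$. The condition $(c_i,m_i)=1$ concerns only $g_i$.

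\begin{lemma}\label{lem:C}
For fixed $g_1,g_2$ we have
\[
\mathcal C=\psi(w_1+w_2)\sum_{\eta\bmod s'}\widehat{\mathcal C}(\eta)\,\eta(c_1')\bar\eta(c_2'),\qquad \widehat{\mathcal C}(\eta)\lesssim\nm{g_1g_2}^{1/2}\frac{s^{1/2}}{s'} .
\]
\end{lemma}

\begin{proof}
For rational $x$ we have the reciprocity law $\psi(x)=\prod_{p\nmid q}e(\{x\}_p)$. Therefore
\[
\psi\Big(\frac{(c_2+c_1j)\overline{m_1}}{fc_1}\Big)=\prod_{p\nmid qm_1}e\Big(\Big\{w_1+\frac{j}{fm_1}\Big\}_p\Big),
\]
and similarly for the second term. It follows that
\[
\mathcal C=\psi(w_1+w_2)\prod_{p\mid s}\mathcal C_p,\qquad \mathcal C_p=\sum_je(\{\vartheta_1\}_p+\{\vartheta_2\}_p).
\]
Here $j$ runs over the units modulo the $p$-part of $f$ with $c_2+c_1j\equiv0$. We take $\vartheta_1=-w_1$ if $p\mid m_1$ and $\vartheta_1=j/(fm_1)$ otherwise, and define $\vartheta_2$ in the same way from $w_2,m_2,\bar j$.

Let $p^{k_i}\,\|\,fm_i$. Then $\mathcal C_p$ is a function of $c_1'/c_2'$ modulo $p^{\max(k_1,k_2)}$. It suffices to bound its multiplicative Fourier coefficients by
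\[
2p^{-|k_1-k_2|/2}|g_1g_2|_p^{-1/2}.
\]
The sum over $j$ is empty unless $(c_1,f)$ and $(c_2,f)$ have the same $p$-part, and this $p$-part bounds its length. Hence $|\mathcal C_p|\leq|g_1g_2|_p^{-1/2}$, which settles the case $k_1=k_2$.

Suppose $k_1>k_2$. Then $p\mid m_1$ and $p\nmid c_1$. So $\mathcal C_p$ is the product of $e(-\{w_1\}_p)$ with a function modulo $p^{k_2}$ bounded by $1$. The coefficients of the first factor are normalized Gauss sums, of modulus at most $2p^{-k_1/2}|g_2|_p^{-1/2}$. Those of the second factor have $\ell^1$-norm at most $p^{k_2/2}$. This gives the bound, and the case $k_2>k_1$ is symmetric.
\end{proof}

\subsection{A variance bound}\label{sec:variance}

Split $\Sigma=\Sigma'\sqcup\Sigma''$, and write the characters of $\G$ accordingly as $\xi'\xi''$. Take numbers $W_v\geq1$, with $W_p$ a power of $p$. Let $W'$ and $W''$ be their products over $\Sigma'$ and $\Sigma''$, and put $D_v=(C_v/W_v)^+$. For a character $\theta$ of $\G$ and a Dirichlet character $\eta$ modulo $s$, let $L(\theta\eta)$ be the value at $z=\frac12$ of $\sum_{(c,qs)=1}\theta(c)\eta(c)c^{-z}$. Define
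\[
\mu(s,\xi')=\frac1{sW''}\sum_{\eta\bmod s}\int_{\xi''\leq W}|L(\omega\xi'\xi''\eta)|^2\dd\xi''.
\]

\begin{lemma}\label{lem:variance}
For $1\ll S,W\ll C^{O(1)}$ we have
\[
\sum_{\substack{s\sim S\\(s,q)=1}}\int_{\xi'\leq W}\mu(s,\xi')^2\dd\xi'\lesssim W'\Big(S+\frac{D}{SW''}\Big).
\]
\end{lemma}

\begin{proof}
\textit{Step 1: opening the square.} All the characters have analytic conductor $O(SWD)$. Apply the approximate functional equation to the underlying primitive character. Extract from the summation variable its part composed of primes dividing $qs$, and remove the dependence of the weight on the character by Mellin inversion. After a dyadic partition, it suffices to prove the lemma with $L(\theta\eta)$ replaced by
\[
X^{-1/2}\sum_{(c,qs)=1}\theta(c)\eta(c)\beta(c),\qquad X^2\lesssim SWD,
\]
where $\beta$ is a fixed bump at scale $X$.

The sum over $\eta$ gives a sum of squares over the reduced classes modulo $s$, which we extend to all classes. We majorize the range of $\xi''$ by a weight whose transform is supported on $|y-1|_v\ll1/W_v$ for $v\in\Sigma''$. Expanding the square leaves pairs $c$, $c+hs$. The terms $h=0$ contribute $\lesssim1$ to $\mu$, which accounts for the term $W'S$.

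In the other terms we separate the variables in $\beta(c+hs)$ by Mellin inversion. We must then bound
\[
\mathcal V=\frac1{X^2}\sum_{s}\int_{\xi'\leq W}\Big|\sum_{h\neq0}\sum_{\substack{c\asymp X\\(c,q)=1}}\gamma_c\,(\Theta\xi')\Big(1+\frac{sh}c\Big)\Big|^2\dd\xi',\qquad|\gamma_c|\leq1.
\]
Here $\Theta(y)$ is $\omega(y)$ times a cutoff to the set of $y\in\G$ with $y_\infty\asymp1$ and $|y-1|_v\ll1/W_v$ for $v\in\Sigma''$. At infinity this cutoff is smooth at scale $1/W_\infty$. In particular $(h,c)$ lies in a set of $O(X^2/(SW''))$ pairs, independent of $s$.

\smallskip
\textit{Step 2: orthogonality in $\xi'$.} We view $x=h/c$ in $\R\times\prod_p\Z_p$ and partition this space into \emph{cells}. A cell is the product of an interval of length $1/(SW_\infty)$ with residue classes modulo the $W_p$. Each cell is cut into $O(D)$ \emph{small cells}, defined in the same way with $W_vD_v$ in place of $W_v$.

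Majorize the range of $\xi'$ as we did for $\xi''$. Each cell then interacts with $O(1)$ others in the $\xi'$-integral. So we may move the sum over cells outside the square.

\smallskip
\textit{Step 3: orthogonality in $s$.} Fix $\xi'$ and a cell $J$, and put $E_s(x)=(\Theta\xi')(1+sx)$. Let $D_0=\prod_pD_p$. We claim that the mean of $E_{s_1}\overline{E_{s_2}}$ over $J$, taken with a smooth weight at infinity, is
\begin{equation}\label{eq:orth}
\lesssim\frac{(s_1-s_2,D_0)}{D_0}\Big(1+\frac{D_\infty|s_1-s_2|}{S}\Big)^{-2}.
\end{equation}
The mean factors over the places. Only those with $D_v>1$ need attention, and there $\omega\xi'$ has conductor $C_v$. At infinity the phase has derivative $\asymp T|s_1-s_2|$, and we integrate by parts. At a prime, write
\[
\frac{1+s_1x}{1+s_2x}=1+(s_1-s_2)u,\qquad u=\frac{x}{1+s_2x}.
\]
If $x$ runs over a class modulo $\max(p,W_p)$ in the support, then so does $u$. By primitivity the mean vanishes unless $C_p\mid(s_1-s_2)\max(p,W_p)$. This leaves only the case $W_p=1$ and $(s_1-s_2,C_p)=C_p/p$. The mean is then $1/p$ times a complete sum of a nontrivial character of $\mathbb F_p$ or $\mathbb F_p^\times$, with one term missing. This proves \eqref{eq:orth}.

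The sum of \eqref{eq:orth} over $s_2$ is $\lesssim1+S/D$. So $E=\sum_se_sE_s$ has mean square $\lesssim(1+S/D)\sum|e_s|^2$ on $J$. The same argument applies to its real derivative divided by $SW_\infty D_\infty$. The Sobolev inequality on each small cell $J'$ now gives
\[
\sum_{J'\subset J}\sup_{J'}|E|^2\lesssim(D+S)\sum_s|e_s|^2.
\]
By duality, for any finitely supported coefficients $\gamma_x$,
\[
\sum_s\Big|\sum_{x\in J}\gamma_xE_s(x)\Big|^2\lesssim(D+S)\sum_{J'\subset J}\Big(\sum_{x\in J'}|\gamma_x|\Big)^2.
\]

\smallskip
\textit{Step 4: counting.} If $h/c$ and $h'/c'$ lie in the same small cell, then $hc'-h'c$ is a multiple of $\prod_pW_pD_p$ of size $O(X^2/(SW_\infty D_\infty))$. As $X^2\lesssim SWD$, it takes $\lesssim1$ values. Given this value and $(h,c')$, the divisor bound leaves $\lesssim1$ choices of $(h',c)$. There are therefore $\lesssim X^2/(SW'')$ such quadruples, and
\[
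\mathcal V\lesssim\frac{W'(D+S)}{SW''}.\qedhere
\]
\end{proof}

\subsection{Bounding $\E$}\label{sec:assembly}

We return to the convention that a letter without the index $v$ denotes a product over $\Sigma$.

\subsubsection{Zero frequencies}

Suppose $m_1=m_2=0$. On a box, $\mathcal I$ is then a superposition of values of $\widehat{\Phi^\square}$ at characters of conductors $C_v$. Lemma \ref{lem:Phi}(a) forces $d_1\gtrsim C^2$, which contradicts $d_1\ll N\lesssim C^{3/2}$. These terms are negligible.

Suppose $m_1=0\neq m_2$. Then $c_1$ is a unit, so $|\mathcal C|\leq1$ and $f\asymp N/d_1$. Mellin inversion, Lemma \ref{lem:gauss} and Lemma \ref{lem:Phi} bound the part of $\mathcal I$ in a given box by
\[
\lesssim\frac{N^2}{a_2^{1/2}}\sup_{\xi_1}\int|\widehat{\Phi^\square}(\xi_1,\xi_2)|\dd\xi_2\lesssim\frac{N^2b_2^{1/2}}{a_2^{1/2}d_1}.
\]
They also force $a_{2,v}\leq\max(C_v,b_{2,v})\leq b_{2,v}C_v/Y_v$ and $d_{2,v}\geq b_{2,v}Y_v$. By \eqref{eq:sizes} there are $O(a_2d_1/(Nd_2))$ values of $m_2$. The contribution to $\E$ is therefore
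\begin{equation}\label{eq:zero}
\lesssim\frac{(a_2b_2)^{1/2}}{d_2}\lesssim\frac{C^{1/2}}{Y^{3/2}}.
\end{equation}
The case $m_2=0\neq m_1$ is symmetric.

\subsubsection{Non-zero frequencies}

Fix $f,m_1,m_2,g_1,g_2$ in \eqref{eq:Ebox}. Then $\K(w_1,w_2)\psi(w_1+w_2)$ is a function $K=\prod_vK_v$ of $c_1'/c_2'\in\G$. The product $w_1w_2$ is a fixed unit divided by $s$. So $|\widehat K|$ and the numbers $k_v(s)=\|K_v\|_2^2$ depend only on $s$. Put
\[
Z_v=\min(b_{1,v},b_{2,v},a_{1,v}^+,a_{2,v}^+).
\]
At each place, parametrize the curve $w_1w_2=\text{const}$ so that $s$ enters only a variable $w_i$ with $\min(b_{i,v},a_{i,v}^+)=Z_v$. By Lemma \ref{lem:K}(b) we can apply \eqref{eq:sieve} with the other variables fixed. Integrating over them gives
\begin{equation}\label{eq:sampling}
\sum_{s\asymp M}k(s)\lesssim(M+Z)\N .
\end{equation}

We now assign each place to $\Sigma'$ or $\Sigma''$ and attach to it numbers $W_v,A_v,B_v$. Below, $|w_i|_v$ denotes the scale of $w_i$. There are two options.
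\begin{itemize}
\item Put $v$ in $\Sigma'$, take any $W_v\geq\max(b_{1,v},b_{2,v},|w_1|_v,|w_2|_v)$, and set
\[
A_v=\N_vW_v,\qquad B_v=\N_v\max(C_v,W_v).
\]
We may assume that $W_p$ is a power of $p$, since rounding it down does not change the condition $\cond(\xi)\leq W_p$ and does not increase $A_p$ or $B_p$.
\item If $\{i,j\}=\{1,2\}$ and $|w_i|_v\geq W_v^\flat\geq\max(C_v,b_{1,v},b_{2,v},|w_j|_v)$, we may instead put $v$ in $\Sigma''$, take $W_v=|w_i|_v$, and set
\[
A_v=\N_vW_v^\flat W_v,\qquad B_v=\N_vW_v^\flat .
\]
\end{itemize}
In both cases $\widehat{K_v}$ is supported on $\cond(\xi)\leq W_v$. In the second case, $K_v$ is $\psi_v(w_i)$ times a function whose transform is supported on $\cond(\xi)\leq W_v^\flat$. That transform has $L^1$-norm $\lesssim(W_v^\flat k_v(s))^{1/2}$, so Lemma \ref{lem:gauss} gives
\begin{equation}\label{eq:flat}
|\widehat{K_v}(\xi)|^2\lesssim k_v(s)W_v^\flat/W_v\qquad(v\in\Sigma'').
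\end{equation}

Insert the Mellin expansion of $K$ and Lemma \ref{lem:C} into \eqref{eq:Ebox}. We obtain
\begin{equation}\label{eq:dual}
\E_\square\lesssim\sum_{f,m_1,m_2}\sum_{g_1,g_2}\int_{\xi\leq W}|\widehat K(\xi)|\,\frac1{s'}\sum_{\eta\bmod s'}|\mathcal D_1\mathcal D_2|\dd\xi,
\end{equation}
where $\mathcal D_i=\sum_{(c,qs)=1}(\omega\xi\eta)(c)c^{-1/2}\beta(c)$ has length $O(N/d_i)$. Each value of $s$, and each value of $s'$, comes from $\lesssim1$ triples $(f,m_1,m_2)$.

Call $(\xi,\eta)$ \emph{polar} if $\omega\xi\eta$ is a principal character times $c^{i\tau}$ with $\tau\lesssim1$. For the other pairs, Mellin inversion and a contour shift give, up to a negligible error,
\[
|\mathcal D_1\mathcal D_2|\lesssim\int_{u\lesssim1}\big|L(\omega\xi\eta\,\nm{\cdot}^{iu})\big|^2\dd u .
\]
The shift of $t$ by $u$ changes $T$ by a factor $\lesssim1$. We use \eqref{eq:flat} on $\Sigma''$ and apply the Cauchy-Schwarz inequality in $f,m_1,m_2$ and $\xi'$. One factor is bounded by \eqref{eq:sampling}. The other is bounded by Lemma \ref{lem:variance}, applied to $s'$ in dyadic ranges between $M^{1/2}$ and $M$. With $W^\flat=\prod_{v\in\Sigma''}W_v^\flat$, the square of the non-polar part of \eqref{eq:dual} is
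\begin{equation}\label{eq:main}
\lesssim(M+Z)\N W^\flat W''\cdot W'\Big(M+\frac{D}{M^{1/2}W''}\Big)=(M+Z)\Big(AM+\frac{B}{M^{1/2}}\Big).
\end{equation}

\subsubsection{Choice of the parameters}

Fix $v$ and omit it as in Section \ref{sec:integrals}. Order the indices so that $b_1\geq b_2$, and so that $\rho_1\leq\rho_2$ if $b_1=b_2$. Since $Q_i/b_i\leq C_v/Y_v$, we have
\begin{equation}\label{eq:M}
M=\frac{Q_1Q_2}{b_1b_2^3\rho_1\rho_2}\leq\frac{C_v^2}{Y_v^2b_2^2\rho_1\rho_2},\qquad Z\leq b_2 .
\end{equation}

\begin{lemma}\label{lem:choice}
The option at $v$ can be chosen so that
\[
A\lesssim\frac{\rho_1\rho_2}{b_2^2},\qquad B\lesssim\frac{Q_1}{b_1b_2^2},\qquad BZ\lesssim M^{1/2},
\]
and so that $W=b_1$ when $b_1<C_v$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:K} throughout.

\textit{Case 1: $b_2<C_v$ and $b_1\neq C_v$.} Here $\rho_1=\rho_2=1$. Put $v$ in $\Sigma'$ with $W=b_1$. Then $A\lesssim b_2^{-2}$ and $B\lesssim Q_1/(b_1b_2^2)$. As $Q_1/b_1\leq Q_2/b_2$, we also have $BZ\lesssim Q_1/(b_1b_2)\leq M^{1/2}$.

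\textit{Case 2: $b_2<C_v=b_1$.} Here $\rho_2=1$ and $M=b_1/(b_2^3\rho_1)$.

If $\rho_1\leq b_1$, put $v$ in $\Sigma'$ with $W=b_1\rho_1$. Then $A=B\lesssim b_2^{-2}$. The third bound follows from $Z\leq\min(b_2,b_1/\rho_1)\leq(b_1b_2/\rho_1)^{1/2}$.

If $\rho_1>b_1$, then $Z=1$. Put $v$ in $\Sigma''$ with $W=|w_1|=b_1\rho_1$ and $W^\flat=b_1$. Then $A\lesssim b_1/b_2^2\leq\rho_1/b_2^2$ and $B\lesssim1/(b_2^2\rho_1)\leq M^{1/2}$.

\textit{Case 3: $C_v\leq b_2$.} Here $Q_i=b_i$, and either $\rho_1=1$ or $b_1=b_2$. In both situations
\[
\rho_1\leq\rho_2,\qquad a_1^-\rho_1\leq\min(\rho_1,b_2),\qquad M^{1/2}\geq\frac1{b_2\rho_2}.
\]
If $\rho_2\leq b_2$, put $v$ in $\Sigma'$ with $W=b_1\rho_2$. Then $A=B\lesssim b_2^{-2}$ and $Z\leq b_2/\rho_2$, which suffices.

If $\rho_2>b_2$, then $Z=1$. When $|w_2|\leq b_1\rho_1$, put $v$ in $\Sigma'$ with $W=b_1\rho_1$. Otherwise put $v$ in $\Sigma''$ with $W=|w_2|$ and $W^\flat=b_1\rho_1$. Either way,
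\[
B=\N b_1\rho_1\lesssim\frac{\min(\rho_1,b_2)}{b_2^2\rho_2}\leq\min\Big(\frac1{b_2^2},M^{1/2}\Big),\qquad A\lesssim Bb_2\rho_2\lesssim\frac{\rho_1}{b_2}\leq\frac{\rho_1\rho_2}{b_2^2}.\qedhere
\]
\end{proof}

Lemma \ref{lem:choice}, \eqref{eq:M} and $b_2\geq Y_v$ give, at every place,
\[
A_vM_v^2\lesssim\frac{C_v^4}{Y_v^{10}},\qquad A_vM_vZ_v\lesssim\frac{C_v^2}{Y_v^5},\qquad B_vM_v^{1/2}\lesssim\frac{C_v^2}{Y_v^5},\qquad \frac{B_vZ_v}{M_v^{1/2}}\lesssim1 .
\]
These correspond to the four terms of \eqref{eq:main}. Multiplying over $v$, we find that \eqref{eq:main} is
\begin{equation}\label{eq:nonpolar}
\lesssim\Big(1+\frac{C^2}{Y^5}\Big)^2 .
\end{equation}

\subsubsection{The polar terms}

For polar pairs $\eta$ is principal and $\xi$ lies in a set of measure $\lesssim1$. We use the trivial bound $\mathcal D_1\mathcal D_2\lesssim N(d_1d_2)^{-1/2}$, together with $s'\gg M^{1/2}$, the Cauchy-Schwarz inequality and \eqref{eq:sampling}. The square of the polar part of \eqref{eq:dual} is then
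\[
\lesssim(M+Z)\frac{\N N^2}{d_1d_2}.
\]
Polar pairs occur only if $W_v\geq C_v$ for all $v$. In the local notation of Lemma \ref{lem:choice}, this forces $b_1\geq C_v$, so that $\N/(d_1d_2)\lesssim C_v^{-2}b_2^{-5}$ at each place. By \eqref{eq:M} and $N^2\lesssim C^3$, the last display is
\begin{equation}\label{eq:polar}
\lesssim\frac{C^3}{Y^9}+\frac{C}{Y^4}.
\end{equation}

\subsection{Subconvexity bound}\label{sec:end}

Since $Y^2\leq C$, both \eqref{eq:polar} and the square of \eqref{eq:zero} are dominated by \eqref{eq:nonpolar}. Summing over the boxes gives $\E\lesssim1+C^2/Y^5$. By \eqref{eq:E},
\[
\frac{|S(N)|^2}{N}\lesssim Y^3+\frac{C^2}{Y^2},
\]
and Theorem \ref{theorem} follows from \eqref{eq:afe}.

Under the hypothesis of \eqref{eq:cor1} we can take $Y=C^{2/5}$. When $q\leq T^{3/2}$, the divisor $r=1$ serves.

For \eqref{eq:cor2}, put $\Delta=(P/T)^+$. The admissible values of $Y$ fill the intervals $[r,rT]$ with $r\mid q$, and consecutive divisors of $q$ have ratio at most $P$. So every gap between admissible values has ratio at most $\Delta$. Hence there is an admissible $Y$ with
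\[
C^{2/5}\Delta^{-3/5}\leq Y\leq C^{2/5}\Delta^{2/5}.
\]
For this value, both $Y^{3/2}$ and $C/Y$ are at most $(C\Delta)^{3/5}$. This proves Corollary \ref{corollary}.

\end{document}
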